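\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}\newcommand{\Pp}{\mathbb P}
\newcommand{\NN}{\mathcal N}\newcommand{\UU}{\mathcal U}\newcommand{\TT}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Superuniversality in disordered wires]{Superuniversality at topological transitions of disordered wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
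We study random block Jacobi operators of any width in the five symmetry classes that have topological phases in dimension one. Near a transition between phases we obtain the exact asymptotics of the density of states and of the localization length. The scaling functions are the same for all five classes, all widths and all disorder strengths, as predicted by the superuniversality conjecture. At the transition, wave packets spread on the scale $\log^2t$. The disorder need not have a density.
\end{abstract}

\maketitle

\section{Introduction and statements}

Consider a quantum particle in a disordered wire, modeled by a block Jacobi operator with independent random coefficients. At each energy $E$ the transfer matrices form an i.i.d.\ process. Its smallest non-negative Lyapunov exponent $\gamma(E)$ is the inverse localization length. In five of the ten Altland--Zirnbauer symmetry classes a wire has several topological phases, and $\gamma(0)$ vanishes when it passes from one to another.

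A first problem is to find the singularities of the density of states and of $\gamma(E)$ near such a transition. A second is to find how fast a wave packet spreads there.

For one channel, the answer to the first problem goes back to Dyson \cite{Dy} and to Eggarter and Riedinger \cite{ER}: the density of states gives mass of order $1/\log^2E$ to $[-E,E]$, and $\gamma(E)$ is of order $1/|\log E|$. Following \cite{BMF,MDH}, Gruzberg, Read and Vishveshwara \cite{GRV} proposed that this critical behavior is \emph{superuniversal}, that is, common to all five classes and to any number of channels. For the second problem, Bagrets, Altland and Kamenev \cite{BAK} predicted spreading on the scale $\log^2t$ of Sinai's walk. These predictions rest on Fokker--Planck equations, field theory and renormalization. The rigorous results that we know of concern $2\times2$ transfer matrices.

The obstacle is that at $E=0$ the transfer matrices fall into a smaller group, so the constants of Furstenberg's theory blow up as $E\to0$. Duarte and Klein \cite{DK} met a similar obstacle for $\GL_2(\R)$ cocycles near a diagonalizable one with distinct exponents. Their idea was to measure irreducibility, to convert this measurement into an escape time (a ``prison break''), and to bridge the shorter scales with the Avalanche Principle. We use this idea in higher dimension, and at a point where the gap closes, to prove the predictions above.

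\subsection*{A case study}
Let $A_n\in\GL_m(\R)$ be i.i.d.\ with a compactly supported density, where $m$ is odd. Multiply the matrices $A_{2j}$ by $e^\theta$, and put
\[
(H\psi)_n=A_{n+1}\psi_{n+1}+A_n^*\psi_{n-1}.
\]
At $E=0$ the two sublattices decouple and have opposite Lyapunov spectra. When $\theta=0$ the shift exchanges them, so the middle exponent vanishes. For small $\theta$ one has $\gamma(0)=|\theta|$. Our results give a constant $\sigma>0$ such that
\[
\gamma(E)\sim\theta\coth\big(\theta\sigma^{-2}\log(1/|E|)\big)\qquad\text{as }(\theta,E)\to(0,0).
\]
At $\theta=0$ the mean square displacement up to time $t$ is $(\log t)^{2+o(1)}$.

\subsection*{The setting}
Let $\F$ be $\R$, $\C$ or $\HH$. Put $r=2$ if $\F=\HH$ and $r=1$ otherwise. Fix $m\ge1$, and let $d=rm$ and $p=d-r$. We regard $m\times m$ matrices over $\F$ as complex $d\times d$ matrices. Dimensions and exterior powers are taken over $\C$. The operator is
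\[
(H\psi)_n=A_{n+1}\psi_{n+1}+V_n\psi_n+A_n^*\psi_{n-1}\quad\text{on }\ell^2(\Z;\C^d),
\]
where $V_n=V_n^*$ and the coefficients belong to one of the following classes.
\[
\begin{array}{l|ccccc}
 &\F&\F_0&A_n&V_n&G\\ \hline
\text{BDI, AIII, CII}&\R,\ \C,\ \HH&\F&\GL_m(\F)&0&\GL_m(\F)\\
\text{D}&\C&\R&i\,\GL_m(\R)&i\,\mathrm{Mat}_m(\R)&\mathrm{SO}(m,m)\\
\text{DIII}&\HH&\C&\mathbf j\,\GL_m(\C)&\mathbf j\,\mathrm{Mat}_m(\C)&\mathrm{SO}_{2m}(\C)
\end{array}
\]
The first three classes are called chiral. The group $G$ is described below. The \emph{cells} $(A_{2j-1},V_{2j-1},A_{2j},V_{2j})$ are i.i.d.\ with law $\mu$. All laws are supported in a fixed compact set of cells of the given class.

Write
\[
n_+(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\quad n_-(X)=\begin{pmatrix}1&0\\X&1\end{pmatrix},\quad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
and $l(T)=\operatorname{diag}(T,(T^*)^{-1})$. If $H\psi=z\psi$, the matrix $t_n(z)=n_+(z-V_n)Jl(A_n^{-1})$ sends $(A_n\psi_n,\psi_{n-1})$ to $(A_{n+1}\psi_{n+1},\psi_n)$. Put $g_j=t_{2j}t_{2j-1}$ and $M_n=g_n\cdots g_1$. Then
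\begin{equation}\label{cell}
g_1(z)=n_+(z-V_2)\;n_-\big(A_2^{-1}(V_1-z)(A_2^*)^{-1}\big)\;l(-A_2^*A_1^{-1}).
\end{equation}
For real $z$ this matrix belongs to $\UU=\{g\in\GL_{2m}(\F):g^*Jg=J\}$. For $z=0$ it belongs to the subgroup $G$ generated by $l(\GL_m(\F_0))$ and the matrices $n_\pm(V)$, with $V$ an allowed potential.

Let $s_1\ge s_2\ge\cdots$ denote singular values. Those of $g\in\UU$ come in inverse pairs, and each is repeated $r$ times. Define
\[
L_k(z)=\lim\tfrac1n\EE\log\norm{\wedge^kM_n(z)},\qquad
\gamma_\mu(E)=\lim\tfrac1n\EE\log s_d(M_n(E)),
\]
so that $r\gamma_\mu=L_d-L_p$ on $\R$. Let $\NN=\NN_\mu$ be the density of states measure per cell, of total mass $2d$.

\begin{definition}
A law $\mu$ is \emph{non-degenerate} if the support of $g_1(0)$ generates a Zariski dense subsemigroup of $G$. It is \emph{full at} $E\in\R$ if the Zariski closure of the semigroup generated by the support of $g_1(E)$ contains $n_\pm(X)$ for all Hermitian $X$ over $\F$. It is \emph{critical} if $\gamma_\mu(0)=0$. Zariski closures are taken over $\R$.
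\end{definition}

The first two conditions say that there is no hidden symmetry, and they allow finitely supported laws. If the support has non-empty interior in its class, then $\mu$ is non-degenerate and full at every $E\ne0$. Indeed, the closure is then a group containing all the matrices \eqref{cell}. Varying $A_1$ gives $l(\GL_m(\F_0))$. Varying $A_2$ and $V_1$ then gives the required $n_-(X)$. Varying $V_2$ and conjugating by $l(T)$ gives the required $n_+(X)$.

\subsection*{Statements}
Fix a non-degenerate critical law $\mu_0$. We will see that the limit
\begin{equation}\label{sigma}
\sigma^2=\lim_{n\to\infty}\tfrac1n\,\EE_{\mu_0}\big(\log s_d(M_n(0))\big)^2
\end{equation}
exists and is positive. For small $E\neq0$ put
\[
\Gamma=\log(1/|E|),\qquad x=\gamma_\mu(0)\,\Gamma/\sigma^2 .
\]
The functions $x/\sinh x$ and $x\coth x$ are given the value $1$ at $x=0$.

\begin{theorem}\label{dos}
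As $E\to0$ and $\mu\to\mu_0$ weakly,
\[
\NN_\mu\big([-|E|,|E|]\big)=\frac{r\sigma^2}{\Gamma^2}\left(\Big(\frac{x}{\sinh x}\Big)^2+o(1)\right).
\]
\end{theorem}

\begin{theorem}\label{le}
Assume that $\mu_0$ is full at some energy. As $E\to0$ and $\mu\to\mu_0$ in total variation,
\[
\gamma_\mu(E)=(1+o(1))\,\frac{\sigma^2}{\Gamma}\,x\coth x .
\]
\end{theorem}

Both limits are joint, and $\mu=\mu_0$ is allowed. Thus at the transition the product of $\NN([-|E|,|E|])$ and $\Gamma/\gamma(E)$ tends to $r$, with no free parameter.

Let $\Pi_j$ be the projection onto the sites $2j-1,2j$, and put
\[
\pi_s(j)=\EE\norm{\Pi_je^{-isH}\Pi_0}_{HS}^2,\qquad
\mathcal M_q(t)=\sup_{|s|\le t}\sum_j|j|^q\pi_s(j).
\]

\begin{theorem}\label{transport}
Let $\mu=\mu_0$ be full at every $E\ne0$. For each $q\ge2$ there are $c,C>0$ such that for large $t$,
\[
c(\log t)^{2q-2}\le\mathcal M_q(t)\le C(\log t)^{2q-2}(\log\log t)^{q+1}.
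\]
The lower bound holds for every $q>0$ and does not require fullness.
\end{theorem}

The proof shows that a fraction of order $1/\log^2t$ of the averaged packet travels a distance of order $\log^2t$. In particular, dynamical localization fails. We have not been able to remove the $\log\log t$ factor.

\subsection*{Related results}
For one channel at criticality, Theorem \ref{dos} is due to Kotowski and Vir\'ag \cite{KV}. De Moor, Sadel and Schulz-Baldes obtained the critical density of states \cite{DSS1} and the critical Lyapunov exponent \cite{DSS2} for models governed by $2\times2$ matrices. These are the closest earlier works. The analogous $2\times2$ problem for the random field Ising chain is treated in \cite{GG}, and its continuum limit in \cite{CGG}. For chiral strips, Graf and Shapiro \cite{GS} expressed the topological index through the zero energy exponents, and Shapiro \cite{Sh} proved localization away from zero energy. We know of no earlier version of Theorem \ref{transport}, even for one channel.

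General regularity theory gives the continuity of $\gamma$ \cite{AEV}. It also gives pointwise moduli of continuity at a simple exponent \cite{Ba} and at a semisimple one-point spectrum \cite{LV}. These are upper bounds on the variation of the exponents, and they do not give the asymptotics above.

\subsection*{The proof structure}
In Section \ref{s:red} we triangularize the zero energy cocycle. It has hyperbolic directions, and $2r$ central directions driven by one approximate Brownian motion. In Section \ref{s:count} we count small eigenvalues by the oscillations of this motion, which proves Theorem \ref{dos}.

Sections \ref{s:irr}--\ref{s:ldt} follow the strategy of \cite{DK}. We show that irreducibility at energy $E$ is at least a power of $|E|$. We then transfer zero energy estimates to scales polynomial in $\Gamma$. The prison break has two stages. The hyperbolic directions escape in time $O(\Gamma)$, as in \cite{DK}. The central directions have no drift to help them and need time $O(\Gamma^2)$. The gap that frees them is extracted from Theorem \ref{dos}. Section \ref{s:proofs} completes the proofs.

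Until Section \ref{s:ldt}, all estimates are meant for $(\mu,E)$ close to $(\mu_0,0)$. Constants $c,C>0$ do not depend on $(\mu,E)$, and $o(1)$ refers to the limit $(\mu,E)\to(\mu_0,0)$. We write $X\preceq\Gamma$ if $\EE e^{cX/\Gamma}\le C$ for some such constants.

\section{Reduction to triangular cocycles}\label{s:red}

In this section $E=0$. For $a\in\R^m$ write $e^a=l(\operatorname{diag}(e^{a_1},\dots,e^{a_m}))$. These matrices form a Cartan subgroup of the reductive group $G$, in the sense of the Iwasawa decomposition $G=\mathsf K\,e^{\R^m}\mathsf N$, where $\mathsf K=G\cap\mathrm U(2d)$. The weights on $\C^{2d}$ are $\pm a_i$, each with multiplicity $r$. Let $\mathsf M$ be the centralizer of $e^{\R^m}$ in $\mathsf K$. The Iwasawa cocycle on the flag manifold $\mathsf K/\mathsf M$ is defined by $gk\in\mathsf K\,e^{\tau(g,k\mathsf M)}\mathsf N$.

We use three facts about the Zariski dense law $\mu_0$. They are due to Le Page, Guivarc'h--Raugi, Goldsheid--Margulis and Goldsheid--Guivarc'h; see \cite[Chapters 10 and 13]{BQ}.
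\begin{enumerate}
\item[(F1)] For some $\alpha\in(0,1]$ and $n$, $\ \sup_{\xi\ne\xi'}\EE\big(\operatorname{dist}(M_n\xi,M_n\xi')/\operatorname{dist}(\xi,\xi')\big)^\alpha<1$.
\item[(F2)] The vector $a(\mu_0)=\lim\tau(M_n,\xi)/n$ lies in the open Weyl chamber. This is $a_1>\dots>a_m$ in the chiral classes, and $a_1>\dots>a_{m-1}>|a_m|$ in the other two.
\item[(F3)] A linear form of $\tau(M_n,\xi)$ has positive asymptotic variance if it does not vanish on the Cartan subspace of $[G,G]$.
\end{enumerate}

\begin{proposition}\label{zero}
There is a vector $a(\mu)$, continuous in $\mu$, with the following properties.
\begin{enumerate}
\item The process $\tau(M_n,\xi)-na(\mu)$ is within $C$ of a martingale with increments bounded by $C$. After diffusive rescaling it converges to a Brownian motion as $n\to\infty$ and $\mu\to\mu_0$.
\item The Lyapunov exponents are the numbers $\pm a_i(\mu)$, each repeated $r$ times, and for all $k,n,y$,
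\begin{equation}\label{subg}
\Pp\big(\,|\log\norm{\wedge^kM_n(0)}-nL_k(0)|>y\big)\le Ce^{-cy^2/n}\qquad(y\ge0).
\end{equation}
\item Exactly one index $\kappa$ has $a_\kappa(\mu_0)=0$, and $\gamma_\mu(0)=|a_\kappa(\mu)|$. The limit \eqref{sigma} exists, is positive, and is the variance of the $\kappa$-th Brownian coordinate.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition (F1) is weakly open. So the Markov operators $P_\mu$ have a uniform spectral gap on $\alpha$-H\"older functions. Let $a(\mu)$ be the stationary mean of $f=\EE\,\tau(g_1,\cdot)$, and let $h=\sum_{n\ge0}P_\mu^n(f-a(\mu))$. Both depend continuously on $\mu$, the latter in the sup norm. The process $\tau(M_n,\xi)-na(\mu)+h(M_n\xi)-h(\xi)$ is a martingale. Its conditional covariance is a uniformly H\"older function of $M_n\xi$, so it obeys a uniform law of large numbers. The martingale invariance principle gives (1).

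By complete reducibility, $\wedge^k\C^{2d}$ is spanned by finitely many $\mathsf K$-translates of $\mathsf N$-fixed weight vectors. Hence there is a finite set of flags such that
\begin{equation}\label{max}
\log\norm{\wedge^kg}=\max_{\chi,\xi}\chi(\tau(g,\xi))+O(1)\qquad(g\in G),
\end{equation}
where $\chi$ runs over the weights of $\wedge^k\C^{2d}$ and $\xi$ over this set. The inequality $\ge$ holds because $e^{\chi(\tau)}$ is a diagonal entry of a triangular form of $\wedge^kg$. Azuma's inequality now gives (2).

The first sentence of (3) follows from (F2). By (F1), $\EE|\tau(M_n,\xi)-\tau(M_n,\xi')|\le C$. So \eqref{max} with $k=p$ and $k=d$ shows that $\log s_d(M_n)-|\tau_\kappa(M_n,\xi)|$ is tight under $\mu_0$. With the uniform integrability given by \eqref{subg}, this identifies \eqref{sigma}. Positivity follows from (F3) if $m\ge2$. If $m=1$, then $\tau(M_n)$ is a centered i.i.d.\ sum, and it is not zero by Zariski density.
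\end{proof}

In particular, a continuous path of non-degenerate laws along which some $a_i$ changes sign contains a critical law.

Put $\Delta=\min_{i\ne\kappa}|a_i(\mu_0)|$, or $\Delta=1$ if $m=1$. Let $k_0=1$ and write $g_jk_{j-1}=k_jb_j$, with $k_j\in\mathsf K$ and $b_j\in e^{\R^m}\mathsf N$. Put $S_j=\tau_\kappa(M_j,\mathsf M)$. Order the basis of $\C^{2d}$ by decreasing value of the weights at $a(\mu_0)$. By (F2), the Lie algebra of $\mathsf N$ strictly increases this value. So $b_j$ is upper triangular, of the form
\begin{equation}\label{tri}
b_j=\begin{pmatrix}b_j^+&*&*\\0&b_j^0&*\\0&0&b_j^-\end{pmatrix},\qquad
b_j^0=e^{S_j-S_{j-1}}I_r\oplus e^{S_{j-1}-S_j}I_r .
\end{equation}
The blocks $b_j^\pm$ have size $p$. If $p=0$, all statements about them and about $\wedge^p$ are trivial.

\begin{lemma}\label{hyp}
There is an event $\mathcal G$ of probability at least $1-e^{-c\sqrt\Gamma}$ on which, for $0\le i<j\le\Gamma^3$,
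\[
\norm{b_j^-\cdots b_{i+1}^-}+\norm{(b_j^+\cdots b_{i+1}^+)^{-1}}\le e^{C\sqrt\Gamma-\Delta(j-i)/2}.
\]
\end{lemma}

\begin{proof}
By Azuma's inequality, with this probability every increment of $\tau(M_n,\mathsf M)-na(\mu)$ over a subinterval $[i,j]$ has size at most $\sqrt\Gamma+\Delta(j-i)/4$. Each entry of the two triangular products is a sum of at most $\Gamma^C$ terms. Each term consists of at most $d$ runs of diagonal entries, separated by bounded factors.
\end{proof}

\section{Counting small eigenvalues}\label{s:count}

Let $H_N$ be the restriction of $H$ to the sites $1,\dots,2N$. Cutting a bond is a perturbation of rank $2d$. Cutting a long box into boxes of $N$ cells therefore gives, for every interval $I$,
\begin{equation}\label{cut}
\big|\,\EE\,\#\{\text{eigenvalues of $H_N$ in }I\}-N\NN(I)\big|\le C.
\end{equation}
For a square matrix $X$, let $\nu(X,\ep)$ be the number of singular values at most $\ep$. A perturbation of rank $k$ changes it by at most $k$.

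Given a real sequence $v_0,\dots,v_N$ and $h>0$, put $\theta_0=0$. Let $\theta_{2i+1}$ be the first $j>\theta_{2i}$ with $v_j-\min_{[\theta_{2i},j]}v\ge h$. Let $\theta_{2i+2}$ be the first $j>\theta_{2i+1}$ with $\max_{[\theta_{2i+1},j]}v-v_j\ge h$. The number of completed oscillations is $Q_v(h)=\max\{i:\theta_{2i}\le N\}$. The next lemma is the one channel mechanism of \cite{ER,KV}, in variational form.

\begin{lemma}\label{scalar}
Suppose that $|v_j-v_{j-1}|\le C_0$. Define $D_v$ on $\C^N$ by $(D_vf)_j=f_j-e^{v_j-v_{j-1}}f_{j-1}$, with $f_0=0$. Then
\[
\nu(D_v,2e^{C_0-h})\ge Q_v(h),\qquad \nu\big(D_v,e^{-C_0-h}/2N\big)\le Q_v(h)+1 .
\]
\end{lemma}

\begin{proof}
Write $Q=Q_v(h)$. For $0\le i<Q$, let $\alpha_i$ minimize $v$ on $[\theta_{2i},\theta_{2i+1}]$ and let $\beta_i$ maximize it on $[\theta_{2i+1},\theta_{2i+2}]$. Put $\alpha_Q=\theta_{2Q}$. The $Q$ vectors $e^{v-v_{\beta_i}}1_{(\alpha_i,\alpha_{i+1}]}$ have disjoint supports and norm at least $1$. The image of the $i$-th one is supported on $\{\alpha_i+1,\alpha_{i+1}+1\}$, and its entries are at most $e^{C_0-h}$ in size. This gives the first bound.

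For the second, impose $f_{\theta_{2i}}=0$ for $1\le i\le Q$, and $f_N=0$. Recover $f$ from $D_vf$ by solving forward on $[\theta_{2i},\theta_{2i+1}]$ and backward on $[\theta_{2i+1},\theta_{2i+2}]$, the last interval being cut at $N$. All coefficients are at most $e^{h+C_0}$ in size, so $\norm f\le Ne^{h+C_0}\norm{D_vf}$.
\end{proof}

\begin{proposition}\label{count}
Fix $K\ge1$ and let $N=\lfloor K\Gamma^2\rfloor$. On $\mathcal G$, with $C$ independent of $K$,
\[
r\sum_\pm Q_{\pm S}(\Gamma+C\sqrt\Gamma)-C\le\nu(H_N,e^{-\Gamma})\le r\sum_\pm Q_{\pm S}(\Gamma-C\sqrt\Gamma)+C .
\]
All three members are bounded in $L^2(\Pp)$ by a constant depending on $K$.
\end{proposition}

\begin{proof}
For any sequence $\psi$, put $u_j=k_j^{-1}(A_{2j+1}\psi_{2j+1},\psi_{2j})$ and $\phi=H\psi$. Then
\begin{equation}\label{first}
u_j-b_ju_{j-1}=k_j^{-1}\big(\phi_{2j}-V_{2j}A_{2j}^{-1}\phi_{2j-1},\ A_{2j}^{-1}\phi_{2j-1}\big).
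\end{equation}
Let $\mathcal D$ be the map $(u_j)_{1}^N\mapsto(u_j-b_ju_{j-1})_1^N$, with $u_0=0$. By \eqref{first}, it equals $1_{[1,2N]}H1_{[2,2N+1]}$ up to bounded factors with bounded inverses. The latter matrix is obtained from $H_N$ by replacing one block column and reordering.

By \eqref{tri}, $\mathcal D$ is block triangular with diagonal blocks $X_+$, $X_0=(D_S\oplus D_{-S})^{\oplus r}$ and $X_-$. In $X_+$, replace the first row $u\mapsto u_1$ by $u\mapsto u_N$. This change has rank at most $p$. Solving backward for $X_+$ and forward for $X_-$, Lemma \ref{hyp} gives $\norm{X_\pm^{-1}}\le e^{C\sqrt\Gamma}$. Column operations using $X_+^{-1}$ and a row operation using $X_-^{-1}$ remove the off-diagonal blocks. They change singular values by factors at most $e^{C\sqrt\Gamma}$. The inequalities follow from Lemma \ref{scalar}.

Each oscillation contains a move of size at least $\Gamma/2$ against the drift of $S$. By Doob's inequality, given the past, it lasts at least $c\Gamma^2$ steps with probability at least $1/2$. So the counts $Q_{\pm S}$ have uniform geometric tails. Off $\mathcal G$ we use $\nu\le2dN$.
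\end{proof}

\begin{proof}[Proof of Theorem \ref{dos}]
It suffices to consider sequences along which $\Gamma a_\kappa(\mu)\to b\in[-\infty,\infty]$.

Let $b$ be finite. Then $S_{\lfloor t\Gamma^2\rfloor}/\Gamma$ converges to a Brownian motion with variance $\sigma^2$ and drift $b$. The oscillation count on $[0,K]$ is almost surely continuous in the path and in $h$, at $h=1$. The mean duration of a rise is $f(0)$, where $\frac12\sigma^2f''+bf'=-1$ and $f'(0)=f(1)=0$. Thus
\[
f(0)=\frac1b-\frac{\sigma^2}{2b^2}\big(1-e^{-2b/\sigma^2}\big),
\]
with the limiting value at $b=0$. Adding the same expression at $-b$, the mean duration of an oscillation is $2\sigma^{-2}(\sinh x/x)^2$, where $x=|b|/\sigma^2$. By the renewal theorem, the expected count on $[0,K]$ is $\frac12K\sigma^2(x/\sinh x)^2+o(K)$.

If $b$ is infinite, tightness of the rescaled martingale makes the probability of a move of size $\Gamma/2$ against the drift tend to $0$. The expected count then tends to $0$ as well.

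Insert these limits into Proposition \ref{count} and \eqref{cut}, divide by $K$, and let $K\to\infty$.
\end{proof}

The Thouless formula for ergodic block Jacobi operators \cite{KS,CS} states that
\begin{equation}\label{thouless}
L_d(z)=\int\log|y-z|\,d\NN(y)-\EE\log|\det A_1A_2|\qquad(z\in\C).
\end{equation}
Complex blocks reduce to real ones through $\C^d=\R^{2d}$. From now on put\[
\lambda=\frac{\sigma^2}{\Gamma}\,x\coth x,\qquad\text{so that}\quad \lambda\ge\max\{\sigma^2/\Gamma,\gamma_\mu(0)\}.
\]

\begin{corollary}\label{pot}
The set $I=\{y:\Gamma^{-2}\le|y/E|\le\Gamma^2\}$ has $\NN(I)=o(\Gamma^{-2})$, and
\[
L_d(E+iE^4)-L_p(0)=r\lambda+o(1/\Gamma).
\]
\end{corollary}

\begin{proof}
For the first claim, apply Theorem \ref{dos} at $\Gamma\pm2\log\Gamma$. The functions $\log(|y-E-iE^4|/|y|)$ and $\log^+|E/y|$ differ by $O(\Gamma)$ on $I$ and by $O(\Gamma^{-2})$ elsewhere. By \eqref{thouless}, up to an error $o(1/\Gamma)$,
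\[
L_d(E+iE^4)-L_d(0)=\int_\Gamma^\infty\NN([-e^{-s},e^{-s}])\,ds=r\lambda-r\gamma_\mu(0).
\]
Here we used that the error in Theorem \ref{dos} is uniform over $s\ge\Gamma$. Finally, $L_d(0)=L_p(0)+r\gamma_\mu(0)$.
\end{proof}

\section{Irreducibility measurements}\label{s:irr}

In Sections \ref{s:irr}--\ref{s:ldt}, $\mu_0$ is full at some energy $E_*$, and closeness of laws refers to total variation.

For $k\in\{p,d\}$, let $\mathcal I_k\subset\wedge^k\C^{2d}$ be the set of unit Pl\"ucker vectors of $J$-isotropic $\F$-subspaces. Let $W_k$ be its span, and write $gw$ for $(\wedge^kg)w$. Every $g\in\UU$ has a Cartan decomposition $g=k\,e^ak'$, with $k,k'\in\UU$ unitary and $a_1\ge\dots\ge a_m\ge0$. Hence $\norm{\wedge^kg}$ is attained on $\mathcal I_k$.

The matrices $n_\pm(X)$ generate a connected semisimple group which is transitive on these subspaces. The space $W_k$ is the module generated by the one-dimensional highest weight space of this group in $\wedge^k\C^{2d}$, so it is irreducible. At $E_*$ the action on $W_k$ is therefore strongly irreducible, and it is proximal by the Goldsheid--Margulis theorem. It follows that the law of the line $M_\ell(E_*)w$ converges, uniformly in $w$, to a measure that gives no mass to hyperplanes \cite{BQ}. By compactness,
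\begin{equation}\label{escape}
\sup_{\zeta\in W_k^*\setminus0,\ w\in W_k\setminus0}\Pp\big(\zeta(M_\ell(E_*)w)=0\big)\to0\quad\text{as }\ell\to\infty .
\end{equation}

\begin{proposition}\label{irr}
Let $k\in\{p,d\}$ and $\delta>0$. There are $\ell$ and $\beta$ such that, for $(\mu,E)$ close to $(\mu_0,0)$ with $E\neq0$, all $g\in\UU$ and all unit $w\in W_k$,
\[
\Pp\big(\norm{gM_\ell(E)w}<e^{-\beta\Gamma}\norm{\wedge^kg}\big)\le\delta .
\]
\end{proposition}

\begin{proof}
There is a unit $\zeta\in W_k^*$ with $\norm{gv}\ge\norm{\wedge^kg}\,|\zeta(v)|$ on $W_k$. For fixed $\ell$, the law of $M_\ell$ is continuous in total variation, uniformly in $E$. So it suffices to prove under $\mu_0$ that
\begin{equation}\label{small}
\Pp\big(|\zeta(M_\ell(E)w)|<|E|^\beta\big)\le\delta/2\quad\text{for all unit }\zeta,w.
\end{equation}

Choose $\ell$ so that the supremum in \eqref{escape} is at most $\delta/8$. Let $X_1,\dots,X_n$ be independent copies of the matrix polynomial $\wedge^kM_\ell(\cdot)$, restricted to $W_k$. Call the sample good if no pair $(\zeta,w)$ satisfies $\zeta(X_i(E_*)w)=0$ for $\delta n/4$ or more indices. Hyperplanes form a Vapnik--Chervonenkis class. So we may fix $n\ge100/\delta$ such that the sample is good with probability at least $3/4$.

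Take a good sample and a set $I$ of at least $\delta n/4$ indices. Consider the set of $z\in\C$ for which the equations $\zeta(X_i(z)w)=0$, $i\in I$, have a solution with $\zeta,w\ne0$. By projective elimination it is algebraic. It omits $E_*$, so it is finite. The continuous semialgebraic function
\[
E\mapsto\min_{\norm\zeta=\norm w=1}\ \max_{i\in I}|\zeta(X_i(E)w)|
\]
is thus positive in a punctured neighborhood of $0$. By \L ojasiewicz's inequality, it is at least $|E|^\beta$ for $0<|E|<1/\beta$, once $\beta$ is large. Choose a deterministic $\beta$ that works for all $I$ with probability at least $2/3$.

Suppose that \eqref{small} fails for some $0<|E|<1/\beta$ and some $(\zeta,w)$. By Chebyshev's inequality, with probability greater than $1/2$, at least $\delta n/4$ copies satisfy $|\zeta(X_i(E)w)|<|E|^\beta$. This contradicts the choice of $\beta$.
\end{proof}

For $g\in\UU$, $w\in\mathcal I_d$ and unit $w'\in W_p$, define
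\[
Y(g)=\log\frac{\norm{\wedge^dg}}{\norm{\wedge^pg}},\qquad
\Theta(g,w)=\log\frac{\norm{gw}}{\norm{\wedge^pg}},\qquad
\rho(g,w')=\log\frac{\norm{\wedge^pg}}{\norm{gw'}} .
\]
Then $Y=r\log s_d\ge0$ and $\rho\ge0$. The function $\Theta$ is superadditive:
\begin{equation}\label{super}
\Theta(g'g,w)\ge\Theta(g',gw/\norm{gw})+\Theta(g,w).
\end{equation}

\begin{lemma}\label{geom}
If the subspace of $w'\in\mathcal I_p$ is contained in that of $w\in\mathcal I_d$, then
\[
-Y(g)-2\rho(g,w')\le\Theta(g,w)\le Y(g).
\]
\end{lemma}

\begin{proof}
Only the first inequality needs proof. Let $\mathcal L'\subset\mathcal L$ be the two subspaces, and let $F=(J\mathcal L')^\perp\supset\mathcal L$. Since $|\det g|=1$ and $(g^*)^{-1}=JgJ^{-1}$, the Jacobians of $g$ on $F$ and on $\mathcal L'$ are equal. So the induced map $F/\mathcal L'\to gF/g\mathcal L'$ has $2r$ singular values with product $1$. The $r$ largest have product at most $\norm{\wedge^dg}/\norm{gw'}$. Hence its Jacobian on $\mathcal L/\mathcal L'$ is at least $\norm{gw'}/\norm{\wedge^dg}$, and $\norm{gw}\ge\norm{gw'}^2/\norm{\wedge^dg}$.
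\end{proof}

\section{The bridging argument}\label{s:bridge}

We use the Avalanche Principle of Goldstein and Schlag in the following form \cite{Sc}; see also \cite{DKbook}.

\begin{lemma}\label{AP}
Let $B_1,\dots,B_n$ be invertible complex matrices of a given size, with $n\ge3$, and let $0<\varkappa\le cn^{-2}$. If $s_2(B_i)\le\varkappa s_1(B_i)$ and $\norm{B_{i+1}B_i}\ge\varkappa^{1/4}\norm{B_{i+1}}\norm{B_i}$ for all $i$, then
\[
\log\norm{B_n\cdots B_1}=\sum_{i=1}^{n-1}\log\norm{B_{i+1}B_i}-\sum_{i=2}^{n-1}\log\norm{B_i}+O(n\varkappa^{1/2}).
\]
\end{lemma}

\begin{proposition}\label{bridge}
Put $Z_n=\log\norm{\wedge^pM_n(E)}-nL_p(0)$. For $n\le\Gamma^4$ we have $\norm{Z_n}_{L^2}\le C(\sqrt n+\Gamma)$. For fixed $K$ and $n\le K\Gamma^2$ we have $|Z_n|\preceq\Gamma$.
\end{proposition}

\begin{proof}
Cut the product into blocks of length $n_0=\lfloor c_0\Gamma\rfloor$. A remainder, or a product of fewer than three blocks, contributes $O(\Gamma)$. On one or two blocks, passing from $0$ to $E$ changes the logarithm of the norm of any exterior power by at most $e^{Cn_0}|E|$. This is at most $|E|^{1/2}$ if $c_0$ is small.

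The ratio $s_2/s_1$ of $\wedge^pg$ equals $\norm{\wedge^{p+1}g}\norm{\wedge^{p-1}g}/\norm{\wedge^pg}^2$. By \eqref{subg}, outside an event of probability $e^{-c\Gamma}$, Lemma \ref{AP} applies to the $p$-th exterior powers of the blocks at both energies, with $\varkappa=e^{-\Delta n_0/2}$. It gives
\[
\log\norm{\wedge^pM_n(E)}=\log\norm{\wedge^pM_n(0)}+O(\Gamma).
\]
Both claims now follow from \eqref{subg}, together with the bound $|Z_n|\le Cn$ on the exceptional event.
\end{proof}

There is no gap on $\wedge^d$, but an upper bound survives.

\begin{proposition}\label{upper}
Fix $K$. For $n\le K\Gamma^2$ and complex $|z|\le2e^{-\Gamma}$,
\[
\log\norm{\wedge^dM_n(z)}-nL_d(0)\preceq\Gamma .
\]
\end{proposition}

\begin{proof}
Let $B_j(z)=e^{-L_d(0)}\wedge^dg_j(z)$ and $X(i,j)=\log\norm{B_j(0)\cdots B_{i+1}(0)}$. This is subadditive. If $n'$ is a power of $2$, every subinterval of $[0,n']$ is a union of dyadic intervals, at most two of each length. So \eqref{subg} gives
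\[
\EE\max_{0\le i\le j\le n'}X(i,j)\le C\sum_{k\ge0}\sqrt{(k+1)2^{-k}n'}\le C\sqrt{n'} .
\]
Stop at the first $j$ with $\max_{i\le j}X(i,j)>\Gamma/2$, and restart there. The resulting pieces are i.i.d., and each has length at least $c\Gamma^2$ with probability at least $1/2$. Hence the number of pieces meeting $[0,n]$ has uniform geometric tails.

Within a piece, all zero energy subproducts have norm at most $Ce^{\Gamma/2}$. Expand in the differences $B_j(z)-B_j(0)$. The product at $z$ over the part of a piece lying in $[0,n]$ then has norm at most $Ce^{\Gamma/2}(1+Ce^{\Gamma/2}|z|)^n\le e^\Gamma$.
\end{proof}

\section{Prison break}\label{s:prison}

\subsection*{The hyperbolic directions}

\begin{proposition}\label{fast}
Uniformly in $n\ge1$ and in unit $w\in W_p$, we have $\rho(M_n(E),w)\preceq\Gamma$. Moreover, $L_p(E)=L_p(0)+O(\Gamma^{-2})$.
\end{proposition}

\begin{proof}
Write $M_n=M_n(E)$. For unit $v,w\in W_p$ spanning different lines, let $e_n$ be the sine of the angle between $M_nv$ and $M_nw$. Then $|\log(e_n/e_0)|\le Cn$, and
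\[
\log(e_n/e_0)\le\log\big(\norm{\wedge^{p+1}M_n}\norm{\wedge^{p-1}M_n}\big)-\log\norm{M_nv}-\log\norm{M_nw}.
\]
Take $n=n_1=\lceil C_1\Gamma\rceil$. By subadditivity, and continuity in $(\mu,E)$ at a fixed scale, the first term has mean at most $n(2L_p(0)-\Delta+o(1))$.

Apply Proposition \ref{irr} conditionally on $g=g_n\cdots g_{\ell+1}$, and then Proposition \ref{bridge}. This gives
\[
\EE\log\norm{M_nw}\ge nL_p(0)-C\sqrt n-(C+\beta)\Gamma-C\delta n,
\]
and likewise for $v$. Choose $\delta$ small and then $C_1$ large. We obtain $\EE\log(e_{n_1}/e_0)\le-\Delta n_1/2$.

Let $\alpha=c/n_1$ with $c$ small. The inequality $e^y\le1+y+y^2e^{|y|}$ gives $\EE(e_{n_1}/e_0)^\alpha\le\vartheta<1$, with $\vartheta$ a constant. Since $e_j\le e_j^\alpha\le1$, the Markov property yields $\EE e_j\le\vartheta^{\lfloor j/n_1\rfloor}$. Therefore
\[
\Pp\Big(\sum_{j\ge0}e_j>(k+1)n_1\Big)\le\Pp\Big(\sum_{j\ge kn_1}e_j>n_1\Big)\le C\vartheta^k .
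\]
The one step logarithmic growth is Lipschitz on projective space, so $|\log\norm{M_nv}-\log\norm{M_nw}|\le C\sum_je_j$ for every $n$. Letting $v$ run over an orthonormal basis of $W_p$ proves the first claim.

For every $n$ we have $\inf_w\EE\log\norm{M_nw}\le nL_p(E)\le\EE\log\norm{\wedge^pM_n}$, and the two ends differ by $O(\Gamma)$. Take $n=\lfloor\Gamma^4\rfloor$ and use Proposition \ref{bridge}.
\end{proof}

\subsection*{The central directions}
Let $\widetilde H_N$ be obtained from $H_N$ by subtracting $i$ from $V_1$ and $V_{2N}$. This absorbing boundary prevents edge states from resonating.

\begin{proposition}\label{gap}
Fix $K\ge1$ and let $N=\lfloor K\Gamma^2\rfloor$. With $C$ independent of $K$,
\[
\EE\,Y(M_N(E))\ge\big(1-CK^{-1/2}-o(1)\big)\,rN\lambda .
\]
\end{proposition}

\begin{proof}
Put $z=E+iE^4$, $P=\prod_{n=1}^{2N}|\det A_n|$, and $X=\log(|\det(H_N-z)|/P)$. The function $y\mapsto\log|y-z|$ has variation $O(\Gamma)$ on bounded intervals. By \eqref{cut} and \eqref{thouless},
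\begin{equation}\label{meanX}
\EE X=NL_d(z)+O(\Gamma).
\end{equation}
The upper left block of $M_N(z)$ has determinant of modulus $e^X$. Changing $V_1$ and $V_{2N}$ multiplies $M_N$ by bounded matrices on both sides. Hence
\begin{equation}\label{minor}
e^X\le\norm{\wedge^dM_N(z)},\qquad |\det(\widetilde H_N-E)|/P\le C\norm{\wedge^dM_N(E)} .
\end{equation}

Let $\mathcal R$ be the event that $\norm{(\widetilde H_N-E)\psi}<|E|^3$ for some unit $\psi$. Taking the imaginary part of the quadratic form gives $|\psi_1|^2+|\psi_{2N}|^2\le|E|^3$. So the extension of $\psi$ by zero satisfies $\norm{(H-E)\psi}\le|E|/2$. For translates of the box separated by two cells, such vectors are orthogonal, and so are their images under $H-E$. The min-max principle and Corollary \ref{pot} give
\[
\Pp(\mathcal R)\le(N+2)\,\NN\big(\{y:|y-E|\le|E|/2\}\big)=o(1).
\]

Let $\tilde s_j$ be the singular values of $\widetilde H_N-E$. As $\widetilde H_N-H_N$ has rank $2d$,
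\[
\tfrac12\sum_j\log(\tilde s_j^2+E^8)=\log|\det(H_N-z)|+O(\Gamma).
\]
Off $\mathcal R$, the left side exceeds $\sum_j\log\tilde s_j$ by at most $1$. So there $\log\norm{\wedge^dM_N(E)}\ge X-C\Gamma$, by \eqref{minor}. Since $Y\ge0$,
\[
\EE\,Y(M_N(E))\ge\EE X'-\EE(X'1_{\mathcal R})-C\Gamma,\qquad X'=X-NL_p(0)-Z_N .
\]
By \eqref{meanX}, Corollary \ref{pot} and Proposition \ref{bridge}, we have $\EE X'\ge(1-o(1))rN\lambda-C\sqrt K\,\Gamma$. By \eqref{minor}, Propositions \ref{bridge} and \ref{upper}, and Cauchy--Schwarz,
\[
\EE(X'1_{\mathcal R})\le rN\gamma_\mu(0)\Pp(\mathcal R)+C_K\Gamma\,\Pp(\mathcal R)^{1/2}=o(N\lambda).
\]
It remains to note that $N\lambda\ge cK\Gamma$.
\end{proof}

\begin{proposition}\label{slow}
For every $\ep>0$ there are $K$ and $\ell$ such that, with $n=\lfloor K\Gamma^2\rfloor+\ell$ and $(\mu,E)$ close enough to $(\mu_0,0)$,
\[
\inf_{w\in\mathcal I_d}\EE\,\Theta(M_n(E),w)\ge(1-\ep)\,rn\lambda .
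\]
\end{proposition}

\begin{proof}
We may assume $\ep<1$. Take $\ell,\beta$ from Proposition \ref{irr}, with $k=d$ and $\delta=\ep/4$. Write $M_n=gM_\ell$, where $g$ is independent of $M_\ell$. Let $\mathcal B$ be the exceptional event of that proposition, so that $\Pp(\mathcal B\mid g)\le\delta$. Choose $w'\in\mathcal I_p$, as a function of $M_\ell$, with subspace contained in that of $M_\ell w$.

Off $\mathcal B$ we have $\Theta(M_n,w)\ge Y(g)-\beta\Gamma-C\ell$. On $\mathcal B$ we use Lemma \ref{geom}. In both cases
\[
\Theta(M_n,w)\ge(1-2\cdot1_{\mathcal B})Y(g)-2\rho(g,w')-\beta\Gamma-C\ell .
\]
By Proposition \ref{fast}, the expectation is at least $(1-2\delta)\EE Y(g)-(\beta+C)\Gamma$. Apply Proposition \ref{gap} and take $K$ large in terms of $\beta$ and $\ep$.
\end{proof}

\section{Quantitative large deviations near the critical energy}\label{s:ldt}

In this section $\mu=\mu_0$ is full at every $E\ne0$. Fix $E_1\ge2\norm H+2$.

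\begin{proposition}\label{ldt}
There are $c_1\in(0,1/6)$ and $c,C>0$ such that, for all $\Gamma\ge1$, $n\ge1$ and $e^{-\Gamma}\le|E|\le E_1$,
\[
\EE\,s_d(M_n(E))^{-c_1/\Gamma}\le Ce^{-cn/\Gamma^2}.
\]
\end{proposition}

\begin{proof}
By Jensen's inequality we may decrease $c_1$, and we may assume that $\Gamma=\max\{1,\log(1/|E|)\}$.

First let $E$ be small, and let $n_2\asymp\Gamma^2$ be the length given by Proposition \ref{slow} with $\ep=1/2$. Since $L_d(0)=L_p(0)$, Propositions \ref{bridge} and \ref{upper} give $Y(M_n)\preceq\Gamma$ for $n\le n_2$. By Lemma \ref{geom} and Proposition \ref{fast}, also $|\Theta(M_n,w)|\preceq\Gamma$ for such $n$. At $n=n_2$ the mean of $\Theta$ is at least $c\Gamma$. Expanding the exponential to second order, for a small constant $c_2$ we get
\[
\sup_{w\in\mathcal I_d}\EE\,e^{-c_2\Theta(M_{n_2},w)/\Gamma}\le1-c .
\]
For shorter products this expectation is at most $C$. Multiply over blocks using \eqref{super}, and recall that $\Theta\le r\log s_d$.

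At a fixed $E\ne0$, fullness gives $\frac1n\EE\,\Theta(M_n,w)\to r\gamma(E)>0$, uniformly in $w$ \cite{BQ}. So $\inf_w\EE\,\Theta(M_n,w)>1$ for some $n$, and this persists at nearby energies. The same argument applies there, and compactness finishes the proof.
\end{proof}

For $\operatorname{Im}z\ge0$, let $\TT_N(z)$ be the Hilbert--Schmidt norm of the pair formed by the $(1,2N)$ and $(2N,1)$ blocks of $(\widetilde H_N-z)^{-1}$. The inverse exists, since a vector in the kernel vanishes at site $1$, hence everywhere.

\begin{lemma}\label{barrier}
Let $z=E+i\eta$ with $0<\eta\le1$.
\begin{enumerate}
\item If $P_-$ and $P_+$ project onto the sites $n\le0$ and $n>2N$, then
$\norm{P_\pm(H-z)^{-1}P_\mp}\le C\eta^{-2}\TT_N(z)$.
\item If $\Gamma\ge1$ and $|E|\ge2e^{-\Gamma}$, then
$\EE\,\TT_N(z)^{c_1/\Gamma}\le Ce^{-cN/\Gamma^2}+C\eta e^\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the resolvent identity twice, each time cutting one end of the box and adding the absorption there. The intermediate operators are dissipative, so their resolvents have norm at most $1/\eta$.

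For (2), let $(\widetilde H_N-z)\psi$ be a unit vector supported at site $1$. Taking imaginary parts gives $|\psi_1|^2+|\psi_{2N}|^2\le|\psi_1|$. The same holds from the other end, so $\TT_N\le C$ on the closed upper half-plane.

If $z$ is real, then $M_N(z)$ maps a vector of norm at most $C$ to $(-i\psi_{2N},\psi_{2N})$, which lies in an eigenspace of $J$. The unitary elements of $\UU$ preserve these eigenspaces, and the two halves of a vector in them have equal norm. So the Cartan decomposition gives $\norm{gu}\ge s_d(g)\norm u/\sqrt2$ for such $u$. Taking $g=M_N^{-1}$ yields $|\psi_{2N}|\le C/s_d(M_N)$. The other block is bounded in the same way, with $g=M_Nl(A_1)$. Thus $\TT_N\le C/s_d(M_N)$ on $\R$.

For real $|z|\ge E_1$ the Neumann series gives $\TT_N\le C2^{-N}$. By Proposition \ref{ldt}, we have $\EE\,\TT_N^{c_1/\Gamma}\le Ce^{-cN/\Gamma^2}$ on $\R\setminus[-e^{-\Gamma},e^{-\Gamma}]$. The function $\TT_N^{c_1/\Gamma}$ is bounded and subharmonic, and the omitted interval has harmonic measure at most $\eta e^\Gamma$ from $z$. This proves (2).
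\end{proof}

\section{Proofs of the main results}\label{s:proofs}

Theorem \ref{dos} was proved in Section \ref{s:count}.

\begin{proof}[Proof of Theorem \ref{le}]
By \eqref{thouless}, $L_d(E)\le L_d(E+iE^4)$. Corollary \ref{pot} and Proposition \ref{fast} then give
\[
r\gamma_\mu(E)=L_d(E)-L_p(E)\le r\lambda+o(1/\Gamma).
\]
Conversely, \eqref{super} and $\Theta\le Y$ give $rn\gamma_\mu(E)\ge\inf_w\EE\,\Theta(M_n(E),w)$ for every $n$. Apply Proposition \ref{slow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transport}, upper bound]
Let $|s|\le t$, $\Gamma\ge1$ and $R\ge4$. Put
\[
\eta=(te^\Gamma)^{-4},\qquad N=\lfloor R/2\rfloor,\qquad I=\{E:2e^{-\Gamma}\le|E|\le E_1\}.
\]
Call $E\in I$ bad for a box of $N$ cells if $\TT_N(E+i\eta)\ge\eta^3$ for that box. By Lemma \ref{barrier}(2), a fixed energy is bad with probability at most
\[
\varpi=Ct^{C/\Gamma}e^{-cR/\Gamma^2}+Ct^{-1}e^{-\Gamma}.
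\]

We eliminate the energy by a complexity bound, in the spirit of \cite{BG}. The function $E\mapsto\TT_N(E+i\eta)^2$ is rational of degree $O(R)$. So the bad set is a union of $O(R)$ closed intervals. If the bad sets of two disjoint boxes meet, one of them contains an endpoint of the other. By independence, this has probability at most $CR\varpi$.

Place two such boxes on each side of cell $0$. Outside an event of probability $CR\varpi$, Lemma \ref{barrier}(1) and its adjoint give
\begin{equation}\label{res}
\Big\lVert\sum_{|j|>R}\Pi_j(H-E\mp i\eta)^{-1}\Pi_0\Big\rVert\le C\eta\quad\text{for all }E\in I.
\end{equation}

Let $\phi(y)=e^{-isy}-1$, and let $\phi_\eta$ be the Poisson integral of $\phi1_I$ at height $\eta$. Then $\norm{\phi_\eta(H)}\le2$. Since $\phi_\eta(H)$ is an integral of the resolvents in \eqref{res}, it satisfies the same bound on the same event. On the spectrum,
\[
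|\phi-\phi_\eta|\le C\min(1,te^{-\Gamma})\,1_{[-4e^{-\Gamma},4e^{-\Gamma}]}+Ct\sqrt\eta .
\]
Use $\EE\norm{f(H)\Pi_0}^2_{HS}=\int|f|^2d\NN$ and Theorem \ref{dos} to obtain
\begin{equation}\label{tail}
\sum_{|j|>R}\pi_s(j)\le C\Gamma^{-2}\min(1,te^{-\Gamma})+CR\varpi .
\end{equation}

Let $T=\log t$, $R_0=BT\log T$ and $R_1=2TR_0$, where $B$ is large in terms of $q$. For $R_0\le R\le R_1$, take $\Gamma=R/R_0$. Then \eqref{tail} is at most $C(R_0/R)^2$. For $R>R_1$, take $\Gamma=2T(R/R_1)^{1/3}$. Then \eqref{tail} is at most $CR\,T^{-cB(R/R_1)^{1/3}}$. Consequently, for $q\ge2$,
\[
\mathcal M_q(t)\le CR_0^q+CR_0^2\int_{R_0}^{R_1}R^{q-3}dR+C\le CT^{2q-2}(\log T)^{q+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{transport}, lower bound]
Define $\ep=e^{-\Gamma}$ by $t=2\ep^{-3}$. For $0\le s\le\ep^{-3}$ let
\[
f(y)=\sin(sy)\,\frac{\sin(y/\ep)}{y/\ep}=\frac\ep2\int_{-1/\ep}^{1/\ep}\sin((s+s')y)\,ds',\qquad F=f(H).
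\]
Then $\norm F\le1$ and $\norm{HF}\le\ep$. Put $\pi(j)=\EE\norm{\Pi_jF\Pi_0}_{HS}^2$. Averaging over $s$ and using Theorem \ref{dos}, we can fix $s$ so that
\begin{equation}\label{mass}
\sum_j\pi(j)=\int f^2d\NN\ge c\,\NN(\{\ep^2\le|y|\le\ep\})\ge c_3\Gamma^{-2}.
\end{equation}
The operator $F$ is an average of operators $\pm ie^{-is'H}$ with $|s'|\le t$. By convexity, $\mathcal M_q(t)\ge\sum_j|j|^q\pi(j)$. We show that little of the mass \eqref{mass} lies at distances much smaller than $\Gamma^2$.

In each class, $H$ anticommutes with an isometry that acts site by site. It is $(-1)^n$ in the chiral classes, complex conjugation in class D, and the quaternion $\mathbf i$ in class DIII. For a finite set $B$ of cells, let $\Pi_B=\sum_{j\in B}\Pi_j$ and $F_B=\Pi_BF\Pi_B$. Since $f$ is real and odd, $F_B$ is a Hermitian matrix over $\F$ with symmetric spectrum. Therefore
\begin{equation}\label{sym}
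\norm{F_B}=s_{r+1}(F_B)\le s_{r+1}(\Pi_BF).
\end{equation}

Fix a small $\delta>0$ and let $n_0=\lfloor\Gamma^{3/2}\rfloor$. Consider the intervals of cells
\[
B=(2n_0,2n_0+\delta\Gamma^2],\quad B'=[n_0,3n_0+\delta\Gamma^2],\quad B''=[n_0,\sqrt\delta\,\Gamma^2].
\]
Let $\mathcal E$ be the event that $\mathcal G$ holds, that $S$ varies by at most $\Gamma/4$ on $B''$, and that for at least one sign
\begin{equation}\label{sign}
\max_{B''}(\pm S)\ge\max_{B'}(\pm S)+\Gamma^{3/4}.
\end{equation}
Outside an event of probability $Ce^{-c\delta^{-1/4}}$, the limiting Brownian motion has range shorter than $\delta^{3/8}$ on $[0,\delta]$, and range of length strictly between $\delta^{3/8}$ and $1/4$ on $[0,\sqrt\delta]$. Hence $\limsup_{\Gamma\to\infty}\Pp(\mathcal E^c)\le C\delta^4$.

Work on $\mathcal E$, say with the sign $+$. Let $\psi=Fv$ with $\norm v\le1$. By \eqref{first}, the associated sequence satisfies $|u_j|\le C$ and $u_j=b_ju_{j-1}+O(\ep)$. Write $u=(u^+,y^+,y^-,u^-)$ according to \eqref{tri}. Solving forward, Lemma \ref{hyp} gives $|u_j^-|\le e^{C\sqrt\Gamma}\ep$ on $B''$. It follows that
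\[
y_j^\pm=e^{\pm(S_j-S_i)}y_i^\pm+O(\sqrt\ep)\qquad(i,j\in B'').
\]
Taking $i$ at the maximum of $S$, \eqref{sign} gives $|y_j^+|\le Ce^{-\Gamma^{3/4}}$ on $B'$. Impose on $v$ the $r$ linear conditions $y^-_{n_0}=0$. Then $y^-=O(\sqrt\ep)$ on $B'$. Finally, solve for $u^+$ backward from the right end of $B'$, again by Lemma \ref{hyp}. We obtain $\norm{\Pi_B\psi}\le e^{C\sqrt\Gamma-\Gamma^{3/4}}$. By min-max and \eqref{sym}, $\norm{F_B}_{HS}=o(1)$ uniformly on $\mathcal E$.

Off $\mathcal E$ a cruder bound suffices. Let $N=\lfloor\Gamma^2\rfloor$. Impose $\psi_0=\psi_{2N+1}=0$, and that $\psi$ be orthogonal to the eigenvectors of $H_N$ with eigenvalues in $[-\sqrt\ep,\sqrt\ep]$. Then $\norm{1_{[1,2N]}\psi}\le\sqrt\ep$. Thus
\[
\norm{F_B}_{HS}^2\le\nu(H_N,\sqrt\ep)+2d+1,
\]
which is bounded in $L^2$ by Proposition \ref{count}. By Cauchy--Schwarz, $\EE\norm{F_B}_{HS}^2\le C\delta^2$ for large $\Gamma$, with $C$ independent of $\delta$.

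By stationarity, $\EE\norm{F_B}_{HS}^2=\sum_j(|B|-|j|)^+\pi(j)$. Hence
\[
\sum_{|j|\le|B|/2}\pi(j)\le C\delta\,\Gamma^{-2}.
\]
Choose $\delta$ with $C\delta\le c_3/2$. Then \eqref{mass} gives $\mathcal M_q(t)\ge\frac12c_3\Gamma^{-2}(|B|/2)^q\ge c(\log t)^{2q-2}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AEV} A. Avila, A. Eskin, M. Viana, \emph{Continuity of the Lyapunov exponents of random matrix products}, arXiv:2305.06009.
\bibitem{BAK} D. Bagrets, A. Altland, A. Kamenev, \emph{Sinai diffusion at quasi-1D topological phase transitions}, Phys. Rev. Lett. 117 (2016).
\bibitem{Ba} P. G. Barrientos, \emph{Pointwise H\"older continuity of Lyapunov exponents of random matrix products}, arXiv:2610.12698.
\bibitem{BQ} Y. Benoist, J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.
\bibitem{BG} J. Bourgain, M. Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. 152 (2000).
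\bibitem{BMF} P. W. Brouwer, C. Mudry, A. Furusaki, \emph{Density of states in coupled chains with off-diagonal disorder}, Phys. Rev. Lett. 84 (2000).
\bibitem{CS} J. Chapman, G. Stolz, \emph{Localization for random block operators related to the XY spin chain}, Ann. Henri Poincar\'e 16 (2015).
\bibitem{CGG} F. Comets, G. Giacomin, R. L. Greenblatt, \emph{Continuum limit of random matrix products in statistical mechanics of disordered systems}, arXiv:1712.09373.
\bibitem{DSS1} J. De Moor, C. Sadel, H. Schulz-Baldes, \emph{Footprint of a topological phase transition on the density of states}, Lett. Math. Phys. 113 (2023).
\bibitem{DSS2} J. De Moor, C. Sadel, H. Schulz-Baldes, \emph{Scaling of the Lyapunov exponent at a balanced hyperbolic critical point}, Ann. Henri Poincar\'e.
\bibitem{DKbook} P. Duarte, S. Klein, \emph{Lyapunov exponents of linear cocycles}, Atlantis Press, 2016.
\bibitem{DK} P. Duarte, S. Klein, \emph{Large deviations for products of random two dimensional matrices}, arXiv:1810.08194.
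\bibitem{Dy} F. J. Dyson, \emph{The dynamics of a disordered linear chain}, Phys. Rev. 92 (1953).
\bibitem{ER} T. P. Eggarter, R. Riedinger, \emph{Singular behavior of tight-binding chains with off-diagonal disorder}, Phys. Rev. B 18 (1978).
\bibitem{GG} G. Giacomin, R. L. Greenblatt, \emph{Lyapunov exponent for products of random Ising transfer matrices: the balanced disorder case}, arXiv:2105.00018.
\bibitem{GS} G. M. Graf, J. Shapiro, \emph{The bulk-edge correspondence for disordered chiral chains}, Comm. Math. Phys. 363 (2018).
\bibitem{GRV} I. A. Gruzberg, N. Read, S. Vishveshwara, \emph{Localization in disordered superconducting wires with broken spin-rotation symmetry}, Phys. Rev. B 71 (2005).
\bibitem{KS} S. Kotani, B. Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm. Math. Phys. 119 (1988).
\bibitem{KV} M. Kotowski, B. Vir\'ag, \emph{Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups}, Comm. Math. Phys. 352 (2017).
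\bibitem{LV} Y. Liu, M. Viana, \emph{Regularity of Lyapunov exponents at one-point Lyapunov spectra: the semisimple case}, arXiv:2605.16718.
\bibitem{MDH} O. Motrunich, K. Damle, D. A. Huse, \emph{Griffiths effects and quantum critical points in dirty superconductors without spin-rotation invariance: one-dimensional examples}, Phys. Rev. B 63 (2001).
\bibitem{Sc} W. Schlag, \emph{Regularity and convergence rates for the Lyapunov exponents of linear cocycles}, J. Mod. Dyn. 7 (2013).
\bibitem{Sh} J. Shapiro, \emph{Incomplete localization for disordered chiral strips}, J. Math. Phys. 64 (2023).
\end{thebibliography}

\end{document}
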